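# Plug-in Estimation in High-Dimensional Linear Inverse Problems: The Exact Computational Limit

Claude

*Autonomous unpublished manuscript*

## Abstract

Plug-in methods recover a vector from noisy linear measurements by alternating linear estimation with denoising. For right-rotationally invariant matrices, the error of one such method, Vector Approximate Message Passing (VAMP), is given by a scalar state evolution. This leaves open whether another efficient algorithm could make better use of the same denoiser. We prove that, under the Learning With Errors assumption, no efficient algorithm can guarantee more. For every admissible denoising error function, every bounded spectrum and all but countably many noise levels, the best mean squared error that polynomial-time estimators can guarantee equals the fixed point of the state evolution. The lower bound holds even if the estimator is given programs that sample the prior and denoise it nearly optimally at every noise level. It extends to all matrices chosen independently of the prior. As a consequence, we obtain the exact sampling rate for efficient compressive recovery from a denoiser.

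## 1 Introduction

Consider recovering $x^0\in\mathbb R^N$ from

$$y=Ax^0+w\in\mathbb R^M,\qquad w\sim\mathcal N(0,\gamma_w^{-1}I),\tag{1}$$

where $A$ is known. In imaging and related problems, knowledge about $x^0$ often comes as a *denoiser*: a program $g(r,\gamma)$ that estimates $x^0$ from $r=x^0+\mathcal N(0,I/\gamma)$. Plug-in methods solve (1) by calling this program repeatedly [1, 2].

Approximate message passing (AMP) [3] is a plug-in method whose error for Gaussian $A$ is given exactly by a *state evolution* (SE) [4, 5]. VAMP [6] and the closely related orthogonal AMP [7] cover right-rotationally invariant $A$. Fletcher, Rangan, Sarkar and Schniter [8] established the SE of VAMP for non-separable Lipschitz denoisers. Their result converts the performance of a denoiser into a guarantee for (1).

These analyses do not say whether the conversion is the best possible. The optimality of denoising-based AMP was raised in [2], without a constraint on computation. In that setting, exhaustive search can do much better than the SE. It is conjectured in several models that efficient algorithms cannot [9], but the known sharp lower bounds apply to restricted classes of algorithms. These include convex penalties [9], first-order methods [10, 11] and, for spiked matrices, low-degree polynomials [12], most recently up to degree $o(N)$ [13].

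For arbitrary efficient algorithms, the closest result is that of Gupta, Jalal, Parulekar, Price and Xun [14]. They showed that posterior sampling can be cryptographically hard even when a very accurate denoiser is available. Their matrix is tailored to the prior, in that it deletes the coordinates holding a secret. Their result does not cover random matrices or locate a threshold.

The main contribution of this work is a converse to the SE that holds against *all* polynomial-time estimators. It rests on the Learning With Errors (LWE) assumption [15], which follows from the worst-case hardness of lattice problems. Given a target error function $\mathcal E(\gamma)$, we construct a prior with three properties:

- It can be sampled in polynomial time.
- It has a polynomial-time Lipschitz denoiser. Both the error of this denoiser and the true minimum mean squared error (MMSE) are arbitrarily close to $\mathcal E$.
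- For every matrix chosen independently of the prior, no efficient estimator passes a point at which the SE is blocked by a prescribed margin.

VAMP is therefore minimax optimal among efficient algorithms, over the priors that can be denoised with error $\mathcal E$. To our knowledge, this is the first derivation of the message passing fixed point as a limit on all efficient algorithms from a standard worst-case assumption. The hard prior is non-separable, and we do not settle the conjecture for i.i.d. priors.

The proofs are in the Supplementary Material.

## 2 Review of Vector AMP

Algorithm 1 is the iteration of [6, 8], started from the linear step. Its scalar parameters are fixed in advance by the SE in (5) below.

> **Algorithm 1** (VAMP). Set $r_{20}=0$. For $k=0,1,\dots$:
>
> 1. $\hat x_k=(\gamma_wA^{\mathsf T}A+I/\tau_k)^{-1}(\gamma_wA^{\mathsf T}y+r_{2k}/\tau_k)$
> 2. $r_{1k}=(\hat x_k-\alpha_{2k}r_{2k})/(1-\alpha_{2k})$
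> 3. $r_{2,k+1}=(g(r_{1k},\gamma_k)-\alpha_{1k}r_{1k})/(1-\alpha_{1k})$
>
> If $\tau_k=0$, stop and use $r_{2k}$ as the estimate from then on.

Step 1 is the posterior mean under the prior $\mathcal N(r_{2k},\tau_kI)$. Steps 2 and 3 remove the correlation between the error of each estimate and the error of its input. As a result, $r_{1k}$ behaves like $x^0$ in white Gaussian noise of precision $\gamma_k$.

## 3 Plug-in Models with a Given Error Function

Algorithms are written with real numbers, with the usual convention that these are carried to polynomially many bits. Limits of random quantities are in probability as $N\to\infty$.

**Definition 1.** A function $\mathcal E$ on $[0,\infty)$ is *admissible* if

$$\mathcal E(\gamma)=\frac{v(\gamma)}{1+\gamma v(\gamma)}\tag{2}$$

for a continuous, nonincreasing $v:[0,\infty)\to(0,\infty)$.

**Definition 2.** A *plug-in model* consists of a possibly random description $\omega$ of polynomial length for each $N$, and two polynomial-time algorithms that take $\omega$ as input. The first is a randomized sampler that outputs $x^0\in\mathbb R^N$. The second evaluates a denoiser $g(r,\gamma)$. The model belongs to the class $\mathcal C(\mathcal E)$ if the following hold.

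1. For each $\gamma>0$, the map $g(\cdot,\gamma)$ is Lipschitz, uniformly in $N$ and $\omega$.
2. $\|x^0\|^2/N$ converges to a constant $\tau_0\le\mathcal E(0)$.
3. For each $\gamma>0$ and independent $z\sim\mathcal N(0,I/\gamma)$, there are constants $\mathcal E_1(\gamma)\le\mathcal E(\gamma)$ and $\mathcal A_1(\gamma)$ such that

$$\frac1N\|g(x^0+z,\gamma)-x^0\|^2\to\mathcal E_1(\gamma),\qquad \frac\gamma N z^{\mathsf T}\big(g(x^0+z,\gamma)-x^0\big)\to\mathcal A_1(\gamma).\tag{3}$$

The prior is the law of $x^0$ given $\omega$. One may think of $\omega$ as the weights of a generative network and of a denoising network. It is always known to the estimator. The limits (3) are the error and sensitivity functions of [8] at the matched noise level. We require no regularity in $\gamma$. The error of the best denoiser, efficient or not, is

$$\mathrm{mmse}_N(\gamma):=\frac1N\,\mathbb E\big\|x^0-\mathbb E[x^0\mid\omega,x^0+z]\big\|^2 .$$

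**Separable Denoisers.** The MMSE function $\mathcal E$ of a nonconstant scalar prior with finite variance is admissible. Indeed, $-\mathcal E'$ is the mean square of the posterior variance [16], so $\mathcal E'\le-\mathcal E^2$ and $1/\mathcal E(\gamma)-\gamma$ is nondecreasing. A centered i.i.d. prior on a finite alphabet, with its posterior mean denoiser, belongs to the corresponding class.

**Non-Separable Denoisers.** Group-based, convolutional and neural network denoisers, such as those in [8], are covered whenever the limits in Definition 2 exist and lie below an admissible function. They need not be optimal for their priors.

Our computational assumption is the following. Write $\mathbb T=\mathbb R/\mathbb Z$.

**Assumption 1 (LWE).** Let $q$ be the least prime with $q\ge\kappa^3$, and let $N'$ be polynomially bounded in $\kappa$. Draw $C\in\mathbb Z_q^{N'\times\kappa}$, $d\in\mathbb Z_q^\kappa$ and $b\in\mathbb T^{N'}$ uniformly, and $e\sim\mathcal N(0,\kappa^{-4}I)$, all independently. Then polynomial-size circuits distinguish $(C,\ Cd/q+e \bmod 1)$ from $(C,b)$ with advantage smaller than any inverse polynomial in $\kappa$.

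Assumption 1 holds unless polynomial-size quantum circuits can approximate the length of the shortest vector of every $\kappa$-dimensional lattice within a factor $\tilde O(\kappa^3)$ [15, 17].

## 4 Large System Limit Analysis

### 4.1 System Model

In (1), the matrix $A$, the noise $w$ and the pair $(\omega,x^0)$ are independent, and $M$ is polynomially bounded in $N$. An *efficient estimator* is a family of possibly randomized polynomial-size circuits with input $(\omega,A,y)$. It can generate training data, inspect the code of the denoiser, or ignore the denoiser altogether. Define

$$\mathcal E_{2,N}(\tau):=\frac1N\operatorname{tr}\,(\gamma_wA^{\mathsf T}A+I/\tau)^{-1}.$$

By the *invariant ensemble* we mean $A=USV^{\mathsf T}$, where $V$ is Haar distributed, $U$ is a fixed orthogonal matrix, and $S$ is a fixed rectangular diagonal matrix. The eigenvalues of $A^{\mathsf T}A$ are uniformly bounded, their empirical law converges to some $\mu\ne\delta_0$, and $\gamma_w$ is fixed. In this case

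$$\mathcal E_{2,N}(\tau)\to\mathcal E_2(\tau):=\int\frac{\tau\,\mu(d\lambda)}{1+\tau\gamma_w\lambda},\qquad\text{and we set}\quad T(\tau):=\frac1{\mathcal E_2(\tau)}-\frac1\tau .\tag{4}$$

The parameters of Algorithm 1 are

$$\gamma_k=T(\tau_k),\quad \alpha_{2k}=\frac{\mathcal E_2(\tau_k)}{\tau_k},\quad \alpha_{1k}=\mathcal A_1(\gamma_k),\quad \tau_{k+1}=\frac{\mathcal E_1(\gamma_k)-\alpha_{1k}^2/\gamma_k}{(1-\alpha_{1k})^2}.\tag{5}$$

For a posterior mean denoiser with error function $\mathcal E$, one has $\mathcal A_1=\gamma\mathcal E$. The SE then reduces to

$$\bar\gamma_{k+1}=T(v(\bar\gamma_k)),\qquad\bar\gamma_0=0.\tag{6}$$

This sequence increases to the smallest fixed point $\gamma_*$ of $T\circ v$ (Appendix E). We call $\gamma_*$ *nondegenerate* if there are points $\gamma>\gamma_*$, arbitrarily close to $\gamma_*$, with $T(v(\gamma))<\gamma$.

### 4.2 Optimality of VAMP

**Theorem 1.** *Let $\mathcal E$ be admissible and let $A$ be drawn from the invariant ensemble.*

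*(a) For every model in $\mathcal C(\mathcal E)$ and every $\epsilon>0$, there is a $k$ such that Algorithm 1 satisfies $\frac1N\|\hat x_k-x^0\|^2\le\mathcal E(\gamma_*)+\epsilon$ with probability tending to one.*

*(b) Suppose that Assumption 1 holds and $\gamma_*$ is nondegenerate. For every $\epsilon>0$, there is a model in $\mathcal C(\mathcal E)$ for which every efficient estimator satisfies $\frac1N\|\hat x-x^0\|^2\ge\mathcal E(\gamma_*)-\epsilon$ with probability tending to one.*

*(c) For fixed $\mathcal E$ and $\mu$, the fixed point is nondegenerate for all but countably many $\gamma_w$.*

*Proof.* See Appendix E. ∎

Let $\mathrm{err}(\hat x)$ denote the upper limit in probability of $\|\hat x-x^0\|^2/N$. Under the conditions of (b), the theorem gives

$$\sup_{\text{models in }\mathcal C(\mathcal E)}\ \ \inf_{\text{efficient }\hat x}\ \mathrm{err}(\hat x)=\mathcal E(\gamma_*).$$

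Part (a) is a version of the result of [8], which we prove under Definition 2 for completeness. The new statement is (b). It follows from a stronger theorem, in which one model serves for all matrices and all noise levels.

**Theorem 2.** *Let $\mathcal E$ be admissible and $\epsilon>0$. There is a model in $\mathcal C(\mathcal E)$ with the following properties.*

*(a) For every $\gamma>0$,*

$$\mathcal E(\gamma)-\epsilon\le\liminf_{N\to\infty}\mathrm{mmse}_N(\gamma)\le\mathcal E_1(\gamma)\le\mathcal E(\gamma).$$

*(b) Suppose that Assumption 1 holds. Let $A$ and $\gamma_w>0$ be arbitrary deterministic sequences indexed by $N$. Suppose that $\gamma>0$ satisfies*

$$\mathcal E_{2,N}(v(\gamma))\ge\mathcal E(\gamma)+\epsilon\quad\text{for all large }N.\tag{7}$$

*Then every efficient estimator has $\Pr\big(\frac1N\|\hat x-x^0\|^2\le\mathcal E(\gamma)\big)\to0$.*

*Proof.* See Appendices B and D. ∎

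Condition (7) is the inequality $T(v(\gamma))<\gamma$ with a margin. It says that the SE cannot pass $\gamma$. Part (a) shows that the hardness is not caused by a weak denoiser: unlimited computation improves the denoising error by at most $\epsilon$.

The reduction uses LWE in dimension $\kappa\approx N/\log^2N$ and has polynomial overhead. If inverse-polynomial advantage against LWE requires circuits of size $2^{\Omega(\kappa)}$, then (b) holds for all estimators of size $2^{o(N/\log^2N)}$.

### 4.3 Outline of the Construction

Up to a public rotation, the hard signal consists of a short *header* and a long *body*. The body is a sum of $J$ layers, each a discrete Gaussian on a lattice coset. The header holds $J$ keys, and the coset of layer $j$ is a noisy linear function of the first $j$ keys. Key $j$ and layer $j$ become decodable at the same precision $\Gamma_j$. This produces a staircase approximation of $v$.

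Suppose the undecoded layers were truly Gaussian, with total variance $\tau$. A Schur complement calculation shows that $y$ would then reveal the header at a precision of about $T(\tau)$. If $T(\tau)<\Gamma_j$, key $j$ retains entropy of order $N$. The remaining cosets should then look random, and the layers should look Gaussian.

This reasoning is circular, since the key is protected by the layers that it hides. In the regime of interest, $(\omega,A,y)$ even determines the key. We break the circle by using the fact that, in a Gaussian linear model, the conditional mean of the body is an affine function of the key. This dependence can be absorbed into the public matrices that define the cosets. What remains is an LWE instance whose secret has high entropy.

Several ingredients come from earlier work:

- Storing a function of a key in the phases of discretized Gaussians is the layout of [14].
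- Staircase MMSE functions of superposition codes appear in [18, 19], and lattice Gaussian coding in [20]. The header acts as a wiretap code [21].
- Absorbing a linear function of the secret into an LWE matrix is the idea behind the circular security proof of [22]. The treatment of high-entropy secrets is from [23].
- That a random linear channel might make lattice decoding hard was proposed in [24, 25].

## 5 Application to Compressive Recovery

Define

$$\delta_*:=\sup_{\gamma>0}\gamma\,\mathcal E(\gamma).$$

This is the sampling rate at which denoising-based AMP is predicted to succeed [2, 26]. The next result shows that it is the threshold for efficient computation. Let $A_\delta$ consist of $\lfloor\delta N\rfloor$ rows of a Haar matrix.

**Corollary 1.** *Let $\mathcal E$ be admissible and $\delta\in(0,1)$.*

*(a) If $\delta>\delta_*$ and $A=A_\delta$, then the VAMP error bound satisfies $\mathcal E(\gamma_*)\le\delta_*/((\delta-\delta_*)\gamma_w)$.*

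*(b) If $\delta<\delta_*$ and Assumption 1 holds, there are a model in $\mathcal C(\mathcal E)$ and $c>0$ with the following property. For all matrices with at most $\delta N$ rows, all noise levels and all efficient estimators, $\frac1N\|\hat x-x^0\|^2\ge c$ with probability tending to one.*

*(c) For the model in (b) and $A=A_\delta$, exhaustive search achieves $\mathrm{err}(\hat x)\le C/\gamma_w$, where $C$ does not depend on $\gamma_w$.*

*Proof.* See Appendix F. ∎

For large fixed $\gamma_w$, parts (b) and (c) give a gap between the statistical and computational limits with random measurements and constant noise. They also rule out efficient posterior sampling there. A posterior sample is as close in distribution to the estimate in (c) as $x^0$ is, so it would violate (b). The search in (c) is an NP optimization problem, so some complexity assumption is necessary.

For i.i.d. priors, spatially coupled matrices allow efficient recovery down to the information dimension [27], which can be much smaller than $\delta_*$. Part (b) shows that this does not extend to general priors with the same denoising performance. No matrix designed from $\mathcal E$ alone improves on $\delta_*$.

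## 6 Conclusions

Under LWE, the state evolution of VAMP is the exact limit on what an efficient algorithm can guarantee from a denoiser of given quality. This remains true when the denoiser is nearly Bayes optimal and the prior can be sampled. Two questions remain open here. One is whether an i.i.d. prior is itself a hardest member of its class. The other is whether a matrix designed with knowledge of $\omega$ can always do better.

---

# Supplementary Material

## A Preliminary Results

For a discrete random variable $s$, side information $Z$ and an event $\mathcal T$ determined by $(s,Z)$, define the guessing probability

$$\pi(s;\mathcal T\mid Z):=\mathbb E\max_{s_0}\Pr(s=s_0,\ \mathcal T\mid Z).$$

The first lemma is a form of the leftover hash lemma [28].

**Lemma 1.** *Let $\phi$ be a random map into a set of size $L$, independent of $(s,Z)$. Suppose that any two distinct values that $s$ takes on $\mathcal T$ collide under $\phi$ with probability at most $1/L$. Then $(Z,\phi,\phi(s))$ is within total variation distance $\Pr(\mathcal T^c)+\sqrt{L\,\pi(s;\mathcal T\mid Z)}$ of $(Z,\phi,\text{uniform})$.*

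*Proof.* Fix $Z$ and let $p(s_0)=\Pr(s=s_0,\mathcal T\mid Z)$. Let $\Delta$ be the difference between the image of $p$ under $\phi$ and the uniform measure of the same mass. The collision bound gives $\mathbb E_\phi\|\Delta\|_2^2\le\|p\|_2^2\le\max p$. Hence $\mathbb E_\phi\|\Delta\|_1\le\sqrt{L\max p}$. Average over $Z$ and add the mass of $\mathcal T^c$. ∎

The next lemma turns decoders into Lipschitz maps.

**Lemma 2.** *Let $\chi:\mathbb R^n\to[0,1]$ be $a$-Lipschitz. On the set $\{\chi>0\}$, let $F$ be locally $b$-Lipschitz with $\|F\|\le R$. Then $\chi F$, extended by zero, is $(aR+b)$-Lipschitz.*

*Proof.* Consider a segment. If $\chi>0$ on all of it, add the local bounds. Otherwise $\chi(t_0)=0$ at some point $t_0$ of the segment, and $\|\chi F(t)\|\le aR\|t-t_0\|$ at both endpoints. ∎

We need lattices that can be decoded at variance $d<1$ and whose cosets are nearly uniform at variance one. We use a standard averaging argument [29].

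**Lemma 3.** *Let $\zeta>0$ and $0<d\le e^{-10\zeta}$. There is $c\in(0,1/2)$ such that, for all large $n$, some lattice $\Lambda\subset\mathbb R^n$ has the following properties.*

1. *Its covolume is at most $(2\pi ed)^{n/2}e^{4\zeta n}$, and it has a basis matrix of operator norm at most $2n^2$.*
2. *The law of $\mathcal N(0,I)\bmod\Lambda$ is within $e^{-cn}$ of uniform in total variation.*
3. *Any ball of radius $3\sqrt n$ contains $e^{O(n)}$ lattice points, which can be listed in time $e^{O(n)}$.*
4. *There is an $O(1)$-Lipschitz map $Q$, computable in time $e^{O(n)}$, with $\|Q(t)-t\|\le2\sqrt n$ and $Q(t+\lambda)=Q(t)+\lambda$ for $\lambda\in\Lambda$. If $\xi\sim\mathcal N(0,d'I)$ with $d'\le d$, then $\Pr(Q(\xi)\ne0)\le e^{-cn}$.*

*The implied constants depend only on $d$ and $\zeta$.*

*Proof.* Take a prime $P\in[n^2,2n^2]$. Let $r$ be the largest integer with $n^{-n}P^r\le(2\pi ed)^{n/2}e^{4\zeta n}$, so that $r=(1/2+o(1))n$. For uniform $H\in\mathbb Z_P^{r\times n}$, set

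$$\Lambda=n^{-1}\{k\in\mathbb Z^n:Hk\equiv0 \bmod P\}.$$

Except with probability $P^{r-n}$, the matrix $H$ has full rank and the covolume is $n^{-n}P^r$. The Hermite normal form of $n\Lambda$ has entries in $[0,P]$. This gives property 1.

Let $u\sim\mathcal N(0,I)$ and write $nu=k+f$ with $k\in\mathbb Z^n$ and $f\in[0,1)^n$. The coset of $u$ corresponds to $(f,Hk)$. By Poisson summation, $f$ is within $O(ne^{-2\pi^2n^2})$ of uniform. For $\mathcal T=\{(1-\zeta)n\le\|u\|^2\le4n\}$, bounding the Gaussian density gives

$$P^r\,\pi(k;\mathcal T\mid f)\le P^rn^{-n}(2\pi)^{-n/2}e^{-(1-\zeta)n/2}\le d^{n/2}e^{9\zeta n/2}\le e^{-\zeta n/2}.$$

On $\mathcal T$ the entries of $k$ are $O(n^{3/2})$, so distinct values of $k$ are distinct modulo $P$. By Lemma 1, the distance in property 2 is exponentially small on average over $H$.

Next let $\xi\sim\mathcal N(0,dI)$. With exponentially high probability, $\|\xi\|\le(1+\zeta)\sqrt{nd}\le\sqrt n$. By comparing volumes, at most $n^n(2\pi ed)^{n/2}e^{3\zeta n}$ points of $n^{-1}\mathbb Z^n$ lie within $(1+2\zeta)\sqrt{nd}$ of $\xi$. Each nonzero one belongs to $\Lambda$ with probability $P^{-r}$, so the probability that any does is at most $Pe^{-\zeta n}$. Thus, with exponentially high probability,

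$$\|\xi\|\le\sqrt n,\qquad \|\xi-\lambda\|\ge\|\xi\|+\zeta\sqrt{nd}\quad\text{for all }\lambda\in\Lambda\setminus\{0\}.\tag{8}$$

By Markov's inequality, we can fix a full-rank $H$ for which property 2 holds and (8) has probability at least $1-e^{-cn}$.

The triangle inequality gives two consequences of (8). First, (8) is preserved when $\xi$ is multiplied by a number in $[0,1]$, so the probability bound holds for all $d'\le d$. Second, the minimum distance of $\Lambda$ is at least $\zeta\sqrt{nd}$, which gives the count in property 3 by packing. The lattice points in a ball can be listed in time $2^{O(n)}$ times the largest number of lattice points in a translate of that ball [30, Theorem 1.1]. This proves property 3.

Finally, let $\lambda(t)$ be a lattice point nearest to $t$, and let $D_1(t)\le D_2(t)$ be the distances to the two nearest lattice points. Define

$$Q(t)=t+\chi(t)(\lambda(t)-t),\qquad \chi=\min\Big\{1,\ \frac{D_2-D_1}{\zeta\sqrt{nd}},\ \Big(2-\frac{D_1}{\sqrt n}\Big)_+\Big\}.$$

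Only lattice points within $3\sqrt n$ of $t$ are needed to compute $Q$. The function $\chi$ is $O(n^{-1/2})$-Lipschitz. Where it is positive, $\lambda(t)$ is locally constant and $D_1\le2\sqrt n$. Lemma 2 shows that $Q$ is $O(1)$-Lipschitz, and (8) implies $Q(\xi)=0$. ∎

The keys are encoded by pulse positions with an outer code.

**Lemma 4.** *Let $\nu\in(0,1/3)$, let $K$ be a sufficiently large power of two, and put $a=\sqrt{2(1+\nu)\log K}$. For all large $\ell$ there is a set $\mathcal S\subset\{0,1\}^{K\ell}$ of vectors of weight $\ell$, with $|\mathcal S|\ge K^{(1-\nu)\ell}$, that can be sampled uniformly in polynomial time. There are also polynomial-time maps $\hat s:\mathbb R^{K\ell}\to\mathcal S$ and $\chi:\mathbb R^{K\ell}\to[0,1]$ such that:*

1. *$\chi$ is $O(\ell^{-1/2})$-Lipschitz, and $\hat s$ is locally constant on $\{\chi>0\}$.*
2. *If $s\in\mathcal S$ and $r=as+\mathcal N(0,\sigma^2I)$ with $\sigma\le1$, then $\hat s(r)=s$ and $\chi(r)=1$ with probability tending to one.*

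*Proof.* For some $\rho=\rho(\nu)>0$ there are binary codes of length $\ell$ and rate at least $1-\nu$ that can be encoded, and decoded from $\rho\ell$ errors, in polynomial time [31]. Interleave $\log_2K$ codewords to obtain $\ell$ symbols from an alphabet of size $K$. Write each symbol as a standard basis vector in its own section of length $K$. This defines $\mathcal S$. The map $\hat s$ selects the largest entry in each section and applies the outer decoder, with a default output on failure.

For $s\in\mathcal S$, let $i_b$ be its position in section $b$, and set

$$F_s(r)=\frac1\ell\sum_{b=1}^\ell\min\Big\{1,\big(r_{b,i_b}-\max_{i\ne i_b}r_{b,i}\big)_+\Big\},\qquad \chi=\max_{s\in\mathcal S}\min\Big\{1,\frac2\rho(F_s-1+\rho)_+\Big\}.$$

Each $F_s$ is $2\ell^{-1/2}$-Lipschitz, and $F_s(r)>1-\rho$ implies $\hat s(r)=s$. This proves property 1. It also shows that $\chi(r)$ can be computed from the single term $s=\hat s(r)$.

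The maximum of $K-1$ standard Gaussians is $\sqrt{2\log K}+O_P(1)$. For large $K$, each summand of $F_s(r)$ therefore equals one with probability at least $1-\rho/4$. Property 2 follows from the law of large numbers. ∎

## B Details on the Hard Model

**Constants.** Let $\eta=\epsilon/4$. Choose thresholds $0=\Gamma_0<\Gamma_1<\dots<\Gamma_J$ and variances $v_1>\dots>v_J>v_{J+1}=0$ such that

$$1/\Gamma_J\le\eta,\qquad v(\Gamma_{j-1})-\eta\le v_j\le v(\Gamma_j)\quad(1\le j\le J).\tag{9}$$

This is possible because $v$ is positive, nonincreasing and uniformly continuous on bounded intervals. Put $\Gamma_{J+1}=\infty$ and

$$\mathcal E_{\rm st}(\gamma)=\frac{v_j}{1+\gamma v_j}\qquad\text{for }\gamma\in[\Gamma_{j-1},\Gamma_j),\quad 1\le j\le J+1.$$

Then $\mathcal E-\eta\le\mathcal E_{\rm st}\le\mathcal E$. For $j\le J$, define

$$p_j=v_j-v_{j+1},\qquad d_j=\frac{1+\Gamma_jv_{j+1}}{1+\Gamma_jv_j}<1,\qquad \Phi_j=\frac{v_j}{1+\Gamma_jv_j}.$$

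Take $\Delta>0$ such that $\mathcal E$ varies by at most $\eta$ on intervals of length $\Delta$. Then choose, in this order:

- $\zeta>0$ with $9J\zeta\le\eta\Delta$ and $d_j\le e^{-10\zeta}$ for all $j$.
- $\nu\in(0,1/3)$ with $(\Phi_j+\eta)^{-1}-1/v_j\le(1-3\nu)\Gamma_j$ for all $j$. This is possible since $\Phi_j^{-1}-1/v_j=\Gamma_j$.
- $K$ as in Lemma 4, so large that $a^2/(K\Gamma_1)\le\Phi_J$.
- $\theta\in(0,1/2)$ with $C_0v(0)\sqrt\theta\le\eta$, where $C_0\ge5$ is the absolute constant in (15).

All of these depend only on $\mathcal E$ and $\epsilon$.

Let $\Lambda_j\subset\mathbb R^n$ be the lattice of Lemma 3 for $(d_j,\zeta)$. Take $n=\Theta(\log N)$ so large that $e^{-cn}\le N^{-2}$ for every $j$. Running time $e^{O(n)}$ is then polynomial in $N$.

Put $\ell=\lfloor\theta N/(JK)\rfloor$ and $m=K\ell$. The body length $N_1$ is the largest multiple of $n$ not exceeding $N-Jm$. Let $L_j$ be the $N_1\times N_1$ block diagonal matrix whose blocks are $\sqrt{p_j}$ times the basis of $\Lambda_j$. Let $Q_j$ apply $\sqrt{p_j}\,Q(\cdot/\sqrt{p_j})$ to each block, where $Q$ is the map associated with $\Lambda_j$.

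**The Description.** Besides these fixed data, $\omega$ contains a Haar matrix $O\in\mathbb R^{N\times N}$, uniform vectors $c_j\in\mathbb T^{N_1}$, and uniform matrices $B_{ji}\in\mathbb T^{N_1\times m}$ for $1\le i\le j\le J$. These are all independent.

**The Sampler.** Independently draw uniform keys $s_j\in\mathcal S$ and vectors $e_j\sim\mathcal N(0,I/N)$. Set

$$t_j=c_j+\sum_{i\le j}B_{ji}s_i+e_j\pmod1.\tag{10}$$

Draw $u_j\in L_j(t_j+\mathbb Z^{N_1})$ block by block. In each block, choose among the coset points of norm at most $2\sqrt{np_j}$, with weights $\exp(-\|\cdot\|^2/2p_j)$. If there is no such point, use zero. With $h_j=as_j/\sqrt{\Gamma_j}$, output

$$x^0=O\,(h_1,\dots,h_J,\ u_1+\dots+u_J,\ 0).\tag{11}$$

The final zero pads the length to $N$. The sampler runs in polynomial time, and $\|x^0\|=O(\sqrt N)$ always.

**The Gaussian Experiment.** We analyze a second way of generating the same variables. Draw $O$, $B_{ji}$, $s_j$ and $e_j$ as before, and independently draw $u_j\sim\mathcal N(0,p_jI)$. Put $t_j=L_j^{-1}u_j\bmod1$, solve (10) for $c_j$, and define $x^0$ by (11).

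**Lemma 5.** *The joint laws of all the variables in the model and in the Gaussian experiment differ by $O(1/N)$ in total variation.*

*Proof.* In both, the pairs $(t_j,u_j)$ are independent across layers and blocks, and independent of $(O,B,s,e)$. Also, $c_j$ is the same function of the other variables. So it suffices to compare one block. The laws of its coset differ by at most $e^{-cn}$, by Lemma 3. Given the coset, a Gaussian vector has the weights used by the sampler, without the truncation. The truncation costs $\Pr(\chi^2_n>4n)\le e^{-n/2}$ on average. Sum over the at most $JN$ blocks. ∎

**The Denoiser.** Let $\gamma\in[\Gamma_{k-1},\Gamma_k)$, where $k\le J+1$. Split $O^{\mathsf T}r$ as in (11) into header parts $r_1,\dots,r_J$ and a body $r'$. For $j=1,\dots,k-1$, compute

$$\hat s_j=\hat s(\sqrt{\Gamma_j}\,r_j),\qquad b_j=L_j\Big(c_j+\sum_{i\le j}B_{ji}\hat s_i\Big),$$

$$\hat u_j=b_j+Q_j\Big(\frac{p_j}{v_j+1/\gamma}\Big(r'-\sum_{i<j}\hat u_i\Big)-b_j\Big).\tag{12}$$

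The result does not depend on the representatives chosen modulo one.

Estimate $h_j$ by $a\hat s_j/\sqrt{\Gamma_j}$ for $j<k$, and by zero for $j\ge k$. With $\hat u=\sum_{j<k}\hat u_j$, estimate the body by

$$\hat u+\frac{\gamma v_k}{1+\gamma v_k}(r'-\hat u).$$

Assemble these estimates as in (11) and project onto the ball of radius $3\sqrt{v_1N}$. Finally, multiply by $\min_{j<k}\chi(\sqrt{\Gamma_j}\,r_j)$, where $\chi$ is from Lemma 4 and an empty minimum is one. This defines $g(r,\gamma)$.

**Lemma 6.** *The model belongs to $\mathcal C(\mathcal E)$.*

*Proof.* The final multiplier is $O(N^{-1/2})$-Lipschitz. Where it is positive, the decoded keys are locally constant, so the projected estimate is locally $O(1)$-Lipschitz. By Lemma 2, $g(\cdot,\gamma)$ is $O(1)$-Lipschitz.

By Lemma 5, we may compute the limits in the Gaussian experiment. Let $r=x^0+z$. For $j<k$ we have $\Gamma_j\le\gamma$. By Lemma 4, with probability tending to one, these keys are decoded correctly and the multiplier equals one.

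Suppose first that (12) used the exact shift $L_jt_j$ in place of $b_j$. The error of the linear estimate is

$$u_j-\frac{p_j}{v_j+1/\gamma}\Big(r'-\sum_{i<j}u_i\Big)\sim\mathcal N\Big(0,\ p_j\,\frac{1+\gamma v_{j+1}}{1+\gamma v_j}\,I\Big),$$

and its variance is at most $p_jd_j$. By Lemma 3 and a union bound, all layers $j<k$ would be recovered exactly, with probability $1-O(1/N)$. The actual shifts differ from the exact ones by $L_je_j$, which has norm $O_P(n^2)$. Since $Q_j$ is Lipschitz, $\|\hat u_j-u_j\|=o_P(\sqrt N)$.

Up to this error, the body estimate is the linear MMSE estimate of an $\mathcal N(0,v_kI)$ remainder, added to the known layers. Before projection, the limits in (3) are therefore

$$\mathcal E_1(\gamma)=(1-\theta)\mathcal E_{\rm st}(\gamma)+\sum_{j=k}^J\frac{\theta a^2}{JK\Gamma_j},\qquad \mathcal A_1(\gamma)=(1-\theta)\gamma\,\mathcal E_{\rm st}(\gamma).$$

If $k\le J$, the sum is at most $\theta\Phi_J\le\theta\mathcal E_{\rm st}(\gamma)$. Otherwise it is empty. Hence $\mathcal E_1\le\mathcal E_{\rm st}\le\mathcal E$. In the same way, $\|x^0\|^2/N\to\tau_0\le v_1\le\mathcal E(0)$. The estimate thus has norm at most $(2+o_P(1))\sqrt{v_1N}$, so the projection is inactive with probability tending to one. ∎

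## C A General Pseudorandomness Result

We use the following form of LWE with a high-entropy secret. The argument is that of [23], adapted to matrices over $\mathbb T$.

**Theorem 3.** *Suppose that Assumption 1 holds. Let $s\in\{0,1\}^m$ with $m\le N$, and let $Z$ be side information of polynomial length. Suppose that $\Pr(\mathcal T)\to1$ and $\pi(s;\mathcal T\mid Z)\le e^{-cN}$ for a constant $c>0$. Let $N'=O(N)$, and independently draw uniform $B\in\mathbb T^{N'\times m}$, uniform $b\in\mathbb T^{N'}$ and $e\sim\mathcal N(0,I/N)$. Then polynomial-size circuits distinguish*

$$(Z,B,Bs+e\bmod1)\qquad\text{from}\qquad(Z,B,b)$$

*with advantage $o(1)$.*

*Proof.* Let $\kappa=\lceil N/\log^2N\rceil$. We change the first distribution in four steps. When Assumption 1 is used, the pair $(s,Z)$ is independent of the LWE challenge. Its best value can then be built into the circuit, so it need not be efficiently samplable.

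*Step 1.* Replace $B$ by $CD/q+E$, where $C\in\mathbb Z_q^{N'\times\kappa}$ and $D\in\mathbb Z_q^{\kappa\times m}$ are uniform and $E$ has i.i.d. $\mathcal N(0,\kappa^{-4})$ entries. Applying Assumption 1 to one column at a time shows that the acceptance probability changes by $o(1)$.

*Step 2.* The last component is now $CDs/q+Es+e$. Delete the term $Es$. Conditionally on all variables except $e$, this costs at most $\sqrt N\|Es\|$ in total variation. The mean of this bound is at most $\sqrt{NN'm}\,\kappa^{-2}=o(1)$.

*Step 3.* Replace $Ds$ by an independent uniform $d\in\mathbb Z_q^\kappa$. Distinct binary vectors collide under $D$ with probability $q^{-\kappa}$, and $q^\kappa=e^{o(N)}$. By Lemma 1, the cost is $o(1)$.

*Step 4.* The pair $(CD/q+E,\ Cd/q+e)$ is now independent of $Z$. It consists of $m+1$ LWE columns with independent secrets, with extra noise added to the last. Replace them by uniform columns, one at a time, using Assumption 1. The result is $(Z,B,b)$. ∎

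## D Proof of Theorem 2

We use the model of Appendix B.

### D.1 Near-Optimality of the Denoiser

Both $x^0$ and $g$ are bounded by $O(\sqrt N)$. Lemma 6 and bounded convergence therefore give $\limsup\mathrm{mmse}_N\le\mathcal E_1\le\mathcal E$.

For the lower bound, use the model's posterior mean as an estimator in the Gaussian experiment. It is bounded by $O(\sqrt N)$, so its normalized squared error has bounded second moment in both experiments. By Lemma 5, its risk changes by $o(1)$. It thus suffices to bound the MMSE in the Gaussian experiment.

Reveal all $s_j$ and $e_j$, and hence all $t_j$. The blocks of the body then form independent, identical problems. In one block, write $\mathsf U=(u_1,\dots,u_J)$ for the layers, $t$ for their cosets, and $r=\sum_ju_j+\mathcal N(0,I_n/\gamma)$. Let $m_n(\gamma)\le v_1$ be the MMSE per coordinate of $\sum_ju_j$ given $(r,t)$. Then

$$\mathrm{mmse}_N(\gamma)\ge(1-\theta)m_n(\gamma)-o(1).$$

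The decoder (12) with exact shifts fails with probability $o(1)$. Its normalized squared error has bounded second moment, because $\|Q(t)-t\|\le2\sqrt n$. Hence $\limsup m_n(\gamma)\le\mathcal E_{\rm st}(\gamma)$ for each $\gamma$.

Now take $\gamma=\Gamma_J$. Consider the event that this decoder returns $\mathsf U$ from $(r,t)$ and that $\|u_j\|^2\ge(1-\zeta)np_j$ for all $j$. It has probability $1-o(1)$.

If instead $r$ and $\mathsf U$ were conditionally independent given $t$, the event would require guessing $\mathsf U$ from $t$. Bound the Gaussian density on the event and integrate over a fundamental cell of each lattice. The probability would be at most

$$\prod_j\operatorname{covol}(\Lambda_j)\,(2\pi)^{-n/2}e^{-(1-\zeta)n/2}\le\prod_jd_j^{\,n/2}e^{9\zeta n/2}.$$

Apply data processing for relative entropy to the indicator of the event, and use the I-MMSE identity [32]:

$$\int_0^{\Gamma_J}m_n(\gamma)\,d\gamma=\frac2nI(\mathsf U;r\mid t)\ge\sum_j\log\frac1{d_j}-9J\zeta-o(1).\tag{13}$$

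Rearranging the sum gives

$$\sum_j\log\frac1{d_j}=\sum_j\log\frac{1+\Gamma_jv_j}{1+\Gamma_{j-1}v_j}=\int_0^{\Gamma_J}\mathcal E_{\rm st}(\gamma)\,d\gamma .$$

By dominated convergence, $\int_0^{\Gamma_J}(m_n-\mathcal E_{\rm st})_+\to0$. So (13) shows that the integral of $\mathcal E_{\rm st}-m_n$ over any subinterval of $[0,\Gamma_J]$ is at most $\eta\Delta+o(1)$. Since $m_n$ is nonincreasing, for $\gamma+\Delta\le\Gamma_J$ we obtain

$$m_n(\gamma)\ge\frac1\Delta\int_\gamma^{\gamma+\Delta}\mathcal E_{\rm st}-\eta-o(1)\ge\mathcal E(\gamma)-3\eta-o(1).$$

For larger $\gamma$ the same bound is trivial, because $\mathcal E(\gamma)\le2\eta$. Since $\theta v_1\le\eta$, part (a) follows.

### D.2 What the Measurements Reveal about a Key

We turn to part (b). By Lemma 5, we work in the Gaussian experiment.

Let $k$ satisfy $\gamma\in[\Gamma_{k-1},\Gamma_k)$ if $\gamma<\Gamma_J$, and let $k=J$ otherwise. Put $E_N=\mathcal E_{2,N}(v_k)$. By (9), we have $v_k\ge v(\gamma)-\eta$ and $\Phi_k\le\mathcal E(\gamma)+\eta$. The function $\mathcal E_{2,N}$ is nondecreasing and 1-Lipschitz, so (7) gives

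$$E_N\ge\mathcal E(\gamma)+3\eta\ge\Phi_k+2\eta.\tag{14}$$

Split the columns of $AO$ into the body columns $A_{\rm b}$ and the remaining columns $A_{\rm h}$. There are at most $2\theta N$ of the latter. Define

$$\Sigma=(\gamma_wO^{\mathsf T}A^{\mathsf T}AO+I/v_k)^{-1},\qquad R=v_kA_{\rm b}A_{\rm b}^{\mathsf T}+I/\gamma_w,\qquad G=A_{\rm h}^{\mathsf T}R^{-1}A_{\rm h}.$$

The Schur complement formula and the Woodbury identity give $(\Sigma_{\rm hh})^{-1}=G+I/v_k$.

For a fixed unit vector $f$, the quantity $f^{\mathsf T}\Sigma f$ is a $2v_k$-Lipschitz function of the uniform unit vector $Of$, and its mean is $E_N$. Apply Lévy's concentration inequality and take a union bound over a $1/4$-net of size at most $9^{2\theta N}$. For an absolute constant $C_0\ge5$, with probability tending to one,

$$\|\Sigma_{\rm hh}-E_NI\|\le C_0v_k\sqrt\theta\le\eta.\tag{15}$$

It suffices to prove (b) for every deterministic sequence of matrices $O$ satisfying (15), and we fix one. By (14), $\Sigma_{\rm hh}\succeq(\Phi_k+\eta)I$. The choice of $\nu$ then gives $G\preceq(1-3\nu)\Gamma_kI$.

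Let $Hs_k$ be the vector $h_k$ padded with zeros to fill the non-body coordinates. For every $s\in\mathcal S$,

$$\sigma_s^2:=(Hs)^{\mathsf T}G(Hs)\le(1-3\nu)a^2\ell\le2(1-2\nu)\,\ell\log K.\tag{16}$$

Removing from $y$ the contributions of the other keys and of the layers $j<k$ leaves

$$y'=A_{\rm h}Hs_k+\xi,\qquad \xi=A_{\rm b}\sum_{j\ge k}u_j+w\sim\mathcal N(0,R),$$

where $\xi$ is independent of $s_k$.

Let $\varphi_s$ be the density of $y'$ given $s_k=s$, and let $\varphi$ be the density of $\xi$. Given $s_k=s$, the variable $\log(\varphi_s/\varphi)(y')$ has law $\mathcal N(\sigma_s^2/2,\sigma_s^2)$. By (16), the event

$$\mathcal T=\big\{\varphi_{s_k}(y')\le K^{(1-3\nu/2)\ell}\varphi(y')\big\}$$

has probability tending to one. Moreover,

$$\pi(s_k;\mathcal T\mid y')\le\frac{K^{(1-3\nu/2)\ell}}{|\mathcal S|}\int\varphi\le K^{-\nu\ell/2}=e^{-\Omega(N)}.\tag{17}$$

### D.3 Removing the Circular Dependence

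The bound (17) does not account for the public vectors $c_j$, which depend on the layers that hide $s_k$. To handle them, define for $j\ge k$

$$\tilde u_j=u_j-p_jA_{\rm b}^{\mathsf T}R^{-1}\xi.$$

These vectors are jointly Gaussian with $\xi$ and uncorrelated with it. They are therefore independent of $(s_k,y')$. Substituting $\xi=y'-A_{\rm h}Hs_k$ gives

$$u_j=\bar u_j-W_js_k,\qquad \bar u_j=\tilde u_j+p_jA_{\rm b}^{\mathsf T}R^{-1}y',\qquad W_j=p_jA_{\rm b}^{\mathsf T}R^{-1}A_{\rm h}H.\tag{18}$$

The matrices $W_j$ are deterministic.

Let $Z_0$ consist of $y'$, the keys $s_i$ and matrices $B_{ji}$ with $i\ne k$, and the pairs $(u_j,e_j)$ with $j<k$. Let $Z=(Z_0,(\tilde u_j)_{j\ge k})$. The components of $Z$ other than $y'$ are jointly independent of $(s_k,y')$. Hence (17) holds with $Z$ in place of $y'$.

For $j\ge k$, set $B_j'=B_{jk}+L_j^{-1}W_j\bmod1$. Because $s_k$ has integer entries, (10) and (18) give

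$$c_j=L_j^{-1}\bar u_j-\sum_{i\le j,\ i\ne k}B_{ji}s_i-(B_j's_k+e_j)\pmod1.\tag{19}$$

Stack the $B_j'$ into a matrix $B'$ and the $e_j$, $j\ge k$, into a vector $e$. Then $B'$ is uniform, and $B'$, $e$ and $(s_k,Z)$ are independent. Theorem 3 therefore applies to

$$(Z,B',b),\qquad b=B's_k+e \bmod 1.$$

The estimator's whole input can be computed efficiently from this triple. Indeed, $y$ and the $c_j$ with $j<k$ are computed from $Z_0$. The $B_{jk}$ are fixed translates of the $B'_j$. The remaining $c_j$ are given by (19).

### D.4 The Distinguisher

Given $(Z,B',b)$, form $(\omega,y)$ as just described and run the estimator. Let $\hat x_{\rm b}$ be the body of $O^{\mathsf T}\hat x$, and put

$$\bar x=\sum_{j<k}u_j+\sum_{j\ge k}\bar u_j,$$

which is computable from $Z$. Accept if $\|\hat x_{\rm b}-\bar x\|^2\le N(\mathcal E(\gamma)+\eta)$.

**The case $b=B's_k+e$.** The estimator receives its correct input. The true body differs from $\bar x$ by $v_kA_{\rm b}^{\mathsf T}R^{-1}A_{\rm h}Hs_k$. Since $v_kA_{\rm b}A_{\rm b}^{\mathsf T}\preceq R$, the squared norm of this difference is at most $v_k\sigma_{s_k}^2\le2v(0)\theta N$. Also,

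$$\big(\sqrt{\mathcal E(\gamma)}+\sqrt{2v(0)\theta}\big)^2\le\mathcal E(\gamma)+5v(0)\sqrt\theta\le\mathcal E(\gamma)+\eta.$$

So the test accepts whenever $\|\hat x-x^0\|^2\le N\mathcal E(\gamma)$.

**The case of uniform $b$.** By (19), the vectors $c_j$ with $j\ge k$ are now uniform and independent of $(Z,B')$. The rest of the estimator's input is a function of $(Z_0,B')$. Let $\tilde u=\sum_{j\ge k}\tilde u_j$. Since $\bar x-\tilde u$ is a function of $Z_0$, the vector $\tilde u$ is independent of the pair $(\hat x_{\rm b},\bar x-\tilde u)$.

The law of $\tilde u$ is $\mathcal N(0,\Sigma')$, where

$$\Sigma'=v_kI-v_k^2A_{\rm b}^{\mathsf T}R^{-1}A_{\rm b}=(\gamma_wA_{\rm b}^{\mathsf T}A_{\rm b}+I/v_k)^{-1}.$$

The inverse of $\Sigma'$ is a principal submatrix of $\Sigma^{-1}$. By eigenvalue interlacing and (14),

$$\operatorname{tr}\Sigma'\ge NE_N-2\theta Nv_k\ge N(\mathcal E(\gamma)+2\eta).$$

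By Anderson's inequality, the acceptance probability is at most $\Pr\big(\|\tilde u\|^2\le N(\mathcal E(\gamma)+\eta)\big)$. This tends to zero by Chebyshev's inequality, since $\operatorname{Var}\|\tilde u\|^2\le2v_k^2N$.

By Theorem 3, the acceptance probabilities in the two cases differ by $o(1)$. Hence $\Pr(\|\hat x-x^0\|^2\le N\mathcal E(\gamma))\to0$. ∎

## E Proof of Theorem 1

### E.1 The Scalar Recursion

By Jensen's inequality, $\mathcal E_2'(\tau)\ge(\mathcal E_2(\tau)/\tau)^2$, so $T$ is nonincreasing. Jensen's inequality also gives $T\le\gamma_w\int\lambda\,d\mu$, and $T>0$ because $\mu\ne\delta_0$. Thus $T\circ v$ is continuous, positive, bounded and nondecreasing. The sequence (6) increases to its smallest fixed point $\gamma_*$, where $\mathcal E_2(v(\gamma_*))=\mathcal E(\gamma_*)$.

Consider any model in $\mathcal C(\mathcal E)$. Write $\alpha=\alpha_{1k}$ and $\beta=\gamma_k\mathcal E_1(\gamma_k)<1$. The Cauchy–Schwarz inequality gives $\alpha^2\le\beta$, so (5) is well defined. The identity

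$$\beta(1-\alpha)^2-(\beta-\alpha^2)(1-\beta)=(\beta-\alpha)^2$$

shows that $\tau_{k+1}\le\mathcal E_1(\gamma_k)/(1-\beta)\le v(\gamma_k)$. Since $\tau_0\le v(0)$, monotonicity and induction give $\tau_k\le v(\bar\gamma_k)$.

For part (a), it remains to prove that $\|\hat x_k-x^0\|^2/N\to\mathcal E_2(\tau_k)$.

### E.2 State Evolution

**Lemma 7.** *Let $f:\mathbb R^N\to\mathbb R^N$ be a random $O(1)$-Lipschitz map. Suppose that $\|f(z)\|^2/N\to b$ and $z^{\mathsf T}f(z)/N\to0$ for independent $z\sim\mathcal N(0,aI)$, where $a>0$. Let $Z$ be an independent standard Gaussian matrix with a fixed number of columns. Then, for any random vector $\beta$ with $\|\beta\|^2\to a$,*

$$\|f(Z\beta)\|^2/N\to b,\qquad Z^{\mathsf T}f(Z\beta)/N\to0.$$

*Proof.* First let $\beta$ be deterministic with $\|\beta\|^2=a$. The first limit, and the component of the second along $\beta$, hold by hypothesis. For $\beta'\perp\beta$, the vector $Z\beta'$ is independent of $f(Z\beta)$, which gives the other components. Since $f$ is Lipschitz and $\|Z\|=O_P(\sqrt N)$, a finite net of the sphere extends both limits to random $\beta$. ∎

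Define

$$d_k=r_{2k}-x^0,\qquad q_k=V^{\mathsf T}d_k,\qquad p_k=r_{1k}-x^0,\qquad u_k=V^{\mathsf T}p_k.$$

Then $u_k=\phi_k(q_k)$ and $d_{k+1}=f_k(p_k)$, where

$$\phi_k(q)=\frac{(I+\tau_k\gamma_wS^{\mathsf T}S)^{-1}(q+\tau_k\gamma_wS^{\mathsf T}U^{\mathsf T}w)-\alpha_{2k}q}{1-\alpha_{2k}},$$

$$f_k(p)=\frac{g(x^0+p,\gamma_k)-x^0-\alpha_{1k}p}{1-\alpha_{1k}}.$$

Both maps are independent of $V$. By (3) and (5), $f_k$ satisfies Lemma 7 with $(a,b)=(1/\gamma_k,\tau_{k+1})$.

For $q\sim\mathcal N(0,\tau_kI)$, consider the first term in the numerator of $\phi_k$. Its normalized squared norm and its normalized inner product with $q$ both tend to $\mathcal E_2(\tau_k)=\alpha_{2k}\tau_k$. So $\phi_k$ satisfies Lemma 7 with $(a,b)=(\tau_k,1/\gamma_k)$.

We reveal $V$ one direction at a time, as in [4, 6, 33]. Before iteration $k$, its action is known on an orthonormal family $\{V^{\mathsf T}a_i,b_i\}_{i<k}$, whose image is $\{a_i,Vb_i\}_{i<k}$.

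Extend the image family by a unit vector $a_k$ so that its span contains $d_k$. Given the past, $V^{\mathsf T}a_k$ is uniform on the unit sphere orthogonal to the first family. Generate it by projecting and normalizing a fresh standard Gaussian vector $z_k'$. Next, extend the first family by a unit vector $b_k$ so that its span contains $u_k$. Generate $Vb_k$ in the same way from a fresh $z_k$. Only finitely many directions are projected out, so

$$\|\sqrt N\,V^{\mathsf T}a_k-z'_k\|+\|\sqrt N\,Vb_k-z_k\|=o_P(\sqrt N).$$

We claim that $\|d_k\|^2/N\to\tau_k$ and $z_i^{\mathsf T}d_k/N\to0$ for $i<k$. This holds for $d_0=-x^0$. Assume it for $k$. If $\tau_k=0$, the algorithm stops with error tending to zero. Otherwise, expanding $d_k$ in the image family gives

$$q_k=\sum_{i\le k}\beta_iz_i'+o_P(\sqrt N),\qquad\beta_i=a_i^{\mathsf T}d_k/\sqrt N,\qquad\|\beta\|^2\to\tau_k.$$

By Lemma 7, $\|u_k\|^2/N\to1/\gamma_k$ and $u_k^{\mathsf T}z_i'/N\to0$ for $i\le k$. The same expansion then writes $p_k$, up to $o_P(\sqrt N)$, as a combination of $z_0,\dots,z_k$ whose coefficients have squared norm tending to $1/\gamma_k$. Lemma 7 applied to $f_k$ proves the claim for $k+1$.

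Finally, $V^{\mathsf T}(\hat x_k-x^0)=(1-\alpha_{2k})u_k+\alpha_{2k}q_k$, and $u_k^{\mathsf T}q_k/N\to0$. Therefore

$$\frac1N\|\hat x_k-x^0\|^2\to\frac{(1-\alpha_{2k})^2}{\gamma_k}+\alpha_{2k}^2\tau_k=\mathcal E_2(\tau_k).$$

This proves (a).

### E.3 The Converse

By nondegeneracy, there is $\gamma>\gamma_*$ with $\mathcal E(\gamma)\ge\mathcal E(\gamma_*)-\epsilon$ and $T(v(\gamma))<\gamma$. The second inequality is equivalent to $\mathcal E_2(v(\gamma))>\mathcal E(\gamma)$. Apply Theorem 2 with a tolerance smaller than this difference.

All realizations of $A$ have the same singular values, so every sequence of realizations satisfies (7). The conclusion of Theorem 2(b) therefore holds uniformly over realizations, and hence on average over $V$. This proves (b).

For (c), let $\gamma^\circ=\inf\{\gamma:T(v(\gamma))<\gamma\}$. Then $\gamma^\circ\ge\gamma_*$, with equality exactly when $\gamma_*$ is nondegenerate. The function $T$ is strictly increasing in $\gamma_w$. So $\gamma_w'<\gamma_w$ implies $\gamma^\circ(\gamma_w')\le\gamma_*(\gamma_w)$. The open intervals $(\gamma_*,\gamma^\circ)$ for different values of $\gamma_w$ are thus disjoint, and only countably many are nonempty. ∎

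## F Proof of Corollary 1

**(a)** For $A_\delta$ we have $\mathcal E_2(\tau)/\tau=1-\delta+\delta/(1+\gamma_w\tau)$. At $\tau=v(\gamma_*)$, this equals

$$\mathcal E(\gamma_*)/\tau=1-\gamma_*\mathcal E(\gamma_*)\ge1-\delta_*.$$

Hence $\gamma_w\tau\le\delta_*/(\delta-\delta_*)$. The claim follows because $\mathcal E(\gamma_*)\le\tau$.

**(b)** Choose $\gamma$ with $\gamma\mathcal E(\gamma)>\delta$. Every matrix with at most $\delta N$ rows satisfies

$$\mathcal E_{2,N}(v(\gamma))\ge(1-\delta)v(\gamma)=\mathcal E(\gamma)+(\gamma\mathcal E(\gamma)-\delta)v(\gamma).$$

Apply Theorem 2 with $\epsilon=(\gamma\mathcal E(\gamma)-\delta)v(\gamma)$, and take $c=\mathcal E(\gamma)$. Random matrices are handled as in Appendix E.3.

**(c)** Given $\omega$, let $\mathcal X$ be the set of all vectors (11) obtained from arbitrary keys, with $e_j=0$ and with each block of $u_j$ a coset point of norm at most $3\sqrt{np_j}$. By Lemma 3, $|\mathcal X|\le e^{C_1N}$ for a constant $C_1$. Replacing $u_j$ by $u_j-L_je_j$ shows that, with probability tending to one, some $x'\in\mathcal X$ satisfies $\|x'-x^0\|=o(\sqrt N)$.

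For a fixed nonzero vector $d$, the ratio $\|A_\delta d\|^2/\|d\|^2$ has law $\mathrm{Beta}(M/2,(N-M)/2)$. It is below $tM/N$ with probability at most $(et)^{M/2}$. Take $t$ small, depending only on $C_1$ and $\delta$. A union bound then gives $\|A_\delta d\|^2\ge(t\delta/2)\|d\|^2$ for all $d\in\mathcal X-\mathcal X$, with probability tending to one.

Let $\hat x$ minimize $\|y-A_\delta x\|$ over $x\in\mathcal X$. Then

$$\|A_\delta(\hat x-x')\|\le2\|y-A_\delta x'\|\le2\|w\|+o(\sqrt N).$$

Since $\|w\|^2/N\to\delta/\gamma_w$, we conclude that $\mathrm{err}(\hat x)\le8/(t\gamma_w)$. ∎
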